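\documentclass[10pt, reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb, cite}
\usepackage{hyperref}

\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Soliton emission from ground states]{Soliton emission from ground states of \\ the cubic Schr\"odinger equation with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We study the equation
\[
(i\partial_t+\Delta)u=Vu-2|u|^2u
\]
on the line, with a potential that has two bound states. We prove that small ground states can fail to be asymptotically stable on the whole line, even though zero is not a resonance and the Fermi golden rule holds. For an open set of potentials, arbitrarily small Schwartz perturbations in any direction outside a subspace of codimension two cause the ground state to emit solitons. In particular, the radiation does not tend to zero in $L^\infty$.
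\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of solutions to
\begin{equation}\label{nls}
i\partial_t u=Hu-2|u|^2u,\qquad H=-\partial_x^2+V,\qquad (t,x)\in\R\times\R,
\end{equation}
with initial data near a ground state. A ground state is called \emph{fully asymptotically stable} if every sufficiently small, smooth, localized perturbation of it evolves into a nearby ground state plus radiation that tends to zero in $L^\infty(\R)$. Under generic spectral conditions, this holds for small ground states when $H$ has one eigenvalue \cite{Chen}. The purpose of this paper is to show that it can fail when $H$ has two.

We impose the standard hypotheses of the theory of radiation damping. For $k>0$, let $\psi_\pm$ be the solution to $H\psi_\pm=k^2\psi_\pm$ such that $\psi_\pm-1_{\pm x>0}\,e^{ik|x|}$ is a multiple of $e^{-ik|x|}$ near each end of the line.

\begin{definition}[Admissible]\label{D:admissible} A real potential $V\in C_c^\infty(\R)$ is \emph{admissible} if the following hold.
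\begin{itemize}
\item[(i)] $H$ has exactly two eigenvalues $E_0<E_1<0$, with real normalized eigenfunctions $\phi_0,\phi_1$, and $H\phi=0$ has no bounded solution $\phi\neq0$.
\item[(ii)] $2E_1-E_0=k^2$ for some $k>0$.
\item[(iii)] (Fermi golden rule) With $g=-2\phi_0\phi_1^2$, we have
\[
\gamma:=\tfrac1{4k}\bigl(|\langle g,\psi_+\rangle|^2+|\langle g,\psi_-\rangle|^2\bigr)>0.
\]
\end{itemize}
\end{definition}

Reflecting $x$ if necessary, we assume throughout that $|\langle g,\psi_+\rangle|\geq|\langle g,\psi_-\rangle|$. We also set
\begin{equation}\label{def:b}
b(V)=\int_\R\bigl(\phi_0^4-8\phi_0^2\phi_1^2+4\phi_1^4\bigr)\,dx.
\end{equation}
For small $\sigma>0$, equation \eqref{nls} has a ground state $e^{-i\omega t}Q_\sigma$ with $\langle Q_\sigma,\phi_0\rangle=\sigma$. Given a Schwartz function $f$ and $\eps>0$, we let $u$ be the solution with
\begin{equation}\label{data}
u|_{t=0}=Q_\sigma+\eps f.
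\end{equation}

Our first result identifies the wave emitted while the excited state decays. Here $\sigma_0(V)>0$ is a small constant, and the constants in $\OO_V(\cdot)$ depend only on $V$.

\begin{theorem}[Profile of the radiation]\label{T1} Let $V$ be admissible and $0<\sigma<\sigma_0(V)$. There exist $k_\sigma=k+\OO_V(\sigma^2)$ and a real-linear surjection $\ell:\mathcal S\to\C$ with the following property. If $\ell(f)\neq0$, then there is a function
\begin{equation}\label{def:q}
q(y)=c\,(y_0-y)^{-1+i\beta}\,1_{y<0},\qquad c\in\C,\quad y_0>0,\quad\beta\in\R,
\end{equation}
such that for each $K\geq1$, with $T=K\eps^{-2}$ and suitable $k_\eps=k_\sigma+\OO(\eps)$, the functions
\[
q_\eps(y):=\eps^{-2}e^{-i(k_\eps x-k_\eps^2T)}u(T,x),\qquad x=2k_\eps T+\eps^{-2}y,
\]
converge weakly to $q$ in $L^2_{\mathrm{loc}}(-2k_\sigma K,\infty)$ as $\eps\to0$. Moreover,
\begin{equation}\label{c-beta}
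\sigma|c|=\tfrac1{4\gamma}|\langle g,\psi_+\rangle|+\OO_V(\sigma^2)\qtq{and}\sigma^2\beta=\tfrac1{4\gamma}b(V)+\OO_V(\sigma^2).
\end{equation}
\end{theorem}

The number $\ell(f)$ is the component of $f$ along the internal mode of $Q_\sigma$. To describe what becomes of the emitted wave, we use the following notion from \cite{ZS}.

\begin{definition}[Soliton eigenvalue]\label{D:eigenvalue} A number $\lambda$ in the upper half-plane $\C_+$ is a \emph{soliton eigenvalue} of $h\in L^2(\R)$ if the Zakharov--Shabat system
\[
\varphi'=\begin{pmatrix}-i\lambda&h\\-\bar h&i\lambda\end{pmatrix}\varphi
\]
has a nonzero solution in $L^2(\R)$.
\end{definition}

When $V=0$, such an eigenvalue corresponds to a soliton of height $2\Im\lambda$ and velocity $-4\Re\lambda$. We can now state the main theorem.

\begin{theorem}[Emission of solitons]\label{T2} Let $V$ be admissible, let $0<\sigma<\sigma_0(V)$, and suppose that
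\begin{equation}\label{condition}
|b(V)|\log\tfrac1\sigma\leq k.
\end{equation}
Let $f\in\mathcal S$ satisfy $\ell(f)\neq0$, and let $n\geq1$. Then there exist $\kappa,K,\eps_0>0$ such that for $0<\eps<\eps_0$, the solution to \eqref{nls} and \eqref{data} obeys
\begin{equation}\label{lower}
\|u(t)\|_{L^\infty(x\geq kt)}\geq\kappa\eps^2\qtq{for all}t\geq K\eps^{-2}.
\end{equation}
For each such $t$, the function $u(t)1_{x\geq kt}$ has at least $n$ soliton eigenvalues with imaginary part at least $\kappa\eps^2$. In particular, $Q_\sigma$ is not fully asymptotically stable.
\end{theorem}

Condition \eqref{condition} is met by an ordinary double well.

\begin{proposition}[Examples]\label{P:example} There is an even admissible $V\leq0$ with $b(V)=0$.
\end{proposition}

For this potential, Theorem~\ref{T2} applies to every small ground state. Thus every neighborhood of zero in Schwartz space contains data whose solutions do not split into a trapped part and a decaying part. Admissibility is an open condition, $b$ is continuous, and $\sigma_0$ is locally uniform in $V$ (for the uniform norm, with supports in a fixed interval). The theorem therefore also applies to all nearby potentials, in the nonempty range $e^{-k/|b(V)|}\leq\sigma<\sigma_0$.

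Theorem~\ref{T2} should be compared with the large literature in which a Fermi golden rule leads to stability. In three dimensions, the excited state of a two-level potential decays into dispersive waves and the ground state is selected \cite{SW, TY}. Results of the same kind hold on the line when the nonlinearity vanishes to high order at zero \cite{BP, BS, GS}. For cubic nonlinearities on the line, decay and modified scattering are known when there is no internal mode; see \cite{Naumkin, GPR, ChenPusateri} for potentials without bound states, \cite{Chen} for one bound state, and \cite{CG, LL} for solitary waves of translation-invariant equations. When an internal mode is present, convergence on compact sets has been proved in \cite{CM2, Martel}, and in \cite{KMM} for the $\phi^4$ kink. For that kink, decay on the whole line is known up to times $\eps^{-4+}$ \cite{DM}. Global decay in the presence of an internal mode was recently obtained for Klein--Gordon equations whose nonlocalized nonlinearity is quartic \cite{CDKP}.

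The closest of these works to ours are \cite{Chen} and \cite{CM2}. They leave open whether the local convergence proved in the second can be upgraded to a global description as in the first. This is a case of the problem of full asymptotic stability surveyed in \cite{Germain}. As explained there, small solitons rule out such a description for data in $H^1$, and one works with localized perturbations in order to exclude them. Our theorem shows that localization does not exclude them, because the radiation damping itself creates them. We do not determine the complete asymptotics of $u$, and we make no claim when \eqref{condition} fails.

The mechanism is as follows. An excited state of size $\eps$ radiates a wave of size $\eps^2$ for a time of order $\eps^{-2}$. A wave packet of height $\eps^2$ and length $\eps^{-2}$ has a fixed size with respect to the scaling of the cubic equation, no matter how small $\eps$ is. As the excited state decays, the frequency of the emitted wave drifts, and $b(V)$ measures this drift. Condition \eqref{condition} says that the drift is too weak to prevent the packet from binding.

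We prove Theorem~\ref{T1} in Section~\ref{S:radiation}. We decompose the solution using a version of the refined profile of Cuccagna and Maeda \cite{CM1}, together with their modulation argument. In the limit $\eps\to0$, we recover a damping law of the kind found in \cite{BP, SW, TY}, keeping track of the phase. We then read off the emitted wave by duality. Only times of order $\eps^{-2}$ are involved.

For Theorem~\ref{T2}, we solve the Zakharov--Shabat system for \eqref{def:q} in terms of special functions, as was done for other potentials in \cite{SY, TV}, and find infinitely many eigenvalues. The main issue is then to follow these eigenvalues for all time. Equation \eqref{nls} is not integrable, and we have no information about what the well emits later. However, the Lax pair is available to the right of the well, as in the half-line problems of \cite{FI}. We show that if the Jost solution is exponentially small along the ray $x=kt$ at one time, then a tiny change of the spectral parameter makes it far smaller at twice that time. This step needs only orbital stability, and so it can be repeated indefinitely.

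Section~\ref{S:notation} contains the linear estimates, the refined profile, and the facts we need about Jost solutions. Section~\ref{S:radiation} is devoted to Theorem~\ref{T1}. In Section~\ref{S:stability} we prove Theorem~\ref{T2} and Proposition~\ref{P:example}.

\section{Notation and preliminary results}\label{S:notation}

We set $\langle h_1,h_2\rangle=\int h_1\bar h_2\,dx$ and $(h_1,h_2)=\Re\langle h_1,h_2\rangle$, and we write $N(u)=-2|u|^2u$. The symbol $d$ denotes a real-linear derivative. The spaces $L^2_\pm$ have norms $\|h\|_\pm=\|\langle x\rangle^{\pm2}h\|_{L^2}$, and $P_c$ is the projection onto the continuous spectrum of $H$.

Constants in $\lesssim_V$ and $\OO_V$ depend only on $V$, locally uniformly. These are the only constants that enter the choice of $\sigma_0$. Constants in $\lesssim$ and $\OO$ may also depend on $\sigma$, $f$, and $K$, while $o(\cdot)$ refers to the limit $\eps\to0$.

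Since zero is not a resonance, we have
\begin{equation}\label{decay}
\|e^{-itH}P_ch\|_-\lesssim_V\langle t\rangle^{-\frac32}\|h\|_+
\end{equation}
(see \cite{Schlag, Goldberg}). We also have the $L^1\to L^\infty$ dispersive estimate \cite{GoldbergSchlag}. By $TT^*$ and the Christ--Kiselev lemma (cf. \cite{Mizumachi}), the solution to $i\partial_tp=Hp+P_c(h_1+h_2)$ with $p(0)=P_ch_0$ thus satisfies
\begin{equation}\label{strichartz}
\|p\|_{L_t^2L^2_-}+\|p\|_{L^6_{t,x}}\lesssim_V\|h_0\|_{L^2}+\|h_1\|_{L_t^2L^2_+}+\|h_2\|_{L_t^1L_x^2}.
\end{equation}
By \eqref{decay}, the operators
\begin{equation}\label{resolvent}
R(E):=(H-E-i0)^{-1}P_c=i\int_0^\infty e^{i\tau(E-H)}P_c\,d\tau,\qquad E\in\R,
\end{equation}
are uniformly bounded from $L^2_+$ to $L^2_-$. They are Lipschitz in $E$ near $k^2$, and the spectral theorem gives $\Im\langle R(k^2)g,g\rangle=\gamma$.

We next construct the profile. For $z=(z_0,z_1)\in\C^2$, we write $I=(I_0,I_1)=(|z_0|^2,|z_1|^2)$. We also put $a_{ij}=\int\phi_i^2\phi_j^2\,dx$ and
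\[
z^{[n]}=z_1^n\bar z_0^{\,n-1}\quad(n\geq1),\qquad z^{[n]}=z_0^{1-n}\bar z_1^{\,-n}\quad(n\leq0).
\]

\begin{lemma}[Refined profile]\label{L:profile} For small $I$, there exist real numbers $\omega_0,\omega_1$ and real functions $A,B,C,G_n\in\langle x\rangle^{-4}H^2$, all depending smoothly on $I$, such that
\[
\Phi(z)=z_0A+z_1B+z_0^2\bar z_1C\qtq{and}X(z)=(-i\omega_0z_0,-i\omega_1z_1)
\]
satisfy
\begin{equation}\label{profile}
H\Phi+N(\Phi)=i\,d\Phi\,X+\mathcal R,\qquad\mathcal R=\sum_{|n|=2,3}z^{[n]}G_n.
\end{equation}
At $I=0$ we have $A=\phi_0$, $B=\phi_1$, and $G_2=g$. Furthermore,
\begin{equation}\label{omega}
\begin{aligned}
\omega_0&=E_0-2a_{00}I_0-4a_{01}I_1+\OO_V(|I|^2),\\
\omega_1&=E_1-4a_{01}I_0-2a_{11}I_1+\OO_V(|I|^2),
\end{aligned}
\end{equation}
and
\begin{equation}\label{profile-mass}
\|\Phi\|_{L^2}^2=M_0(I)+M_1(I)\Re[z_1\bar z_0]+M_2(I)\Re[z_1^2\bar z_0^2],
\end{equation}
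where the $M_j$ are smooth, $M_0=I_0+I_1+\OO_V(|I|^2)$, and $M_1=\OO_V(I_1)$.
\end{lemma}

\begin{proof} Expanding the cube gives $N(\Phi)=\sum_{|n|\leq3}z^{[n]}G_n$, where the $G_n$ are real polynomials in $I,A,B,C$. In particular,
\begin{align*}
G_0&=-2I_0A^3-4I_1AB^2+\OO_V(|I|^2),& G_{-1}&=-2A^2B+\OO_V(|I|),\\
G_1&=-4I_0A^2B-2I_1B^3+\OO_V(|I|^2),& G_2&=-2AB^2+\OO_V(|I|).
\end{align*}
Thus \eqref{profile} follows from the system
\[
(H-\omega_0)A=-G_0,\quad(H-\omega_1)B=-G_1,\quad(H-2\omega_0+\omega_1)C=-G_{-1},
\]
which we supplement with $\langle A,\phi_0\rangle=\langle B,\phi_1\rangle=1$. The eigenvalues of $H$ are simple, and $2E_0-E_1$ lies below the spectrum. Hence the system is solvable at $I=0$, and its linearization there is triangular and invertible. The implicit function theorem provides the solution, and pairing with $\phi_0$ and $\phi_1$ gives \eqref{omega}.

In \eqref{profile-mass}, only the bound on $M_1$ needs proof. By \eqref{profile}, the derivative of $\|\Phi\|_{L^2}^2$ along $X$ is $2(\Phi,i\mathcal R)=\OO_V(I_1)$. On the other hand, \eqref{profile-mass} shows that it equals $(\omega_1-\omega_0)M_1\Im[z_1\bar z_0]+\OO_V(I_1)$. Therefore $M_1(I_0,0)=0$.
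\end{proof}

The ground states are $Q_\sigma=\Phi(\sigma,0)$, and they are Schwartz functions. The solution to \eqref{nls} and \eqref{data} is global and remains in $\mathcal S$. Small ground states are nondegenerate minimizers of the energy at fixed mass, so the conservation laws give orbital stability in the form
\begin{equation}\label{orbital}
\sup_{t\geq0}\,\inf_{\vartheta\in\R}\|u(t)-e^{i\vartheta}Q_\sigma\|_{H^1}\leq C(V,\sigma,f)\,\eps
\end{equation}
(see \cite{RW}).

We turn to the Zakharov--Shabat system. Given $h\in\mathcal S$ and $\lambda\in\C_+$, the normalized Jost solution $m=(m_1,m_2)$ is defined by
\begin{equation}\label{jost}
m_1'=-2i\lambda m_1+hm_2,\qquad m_2'=-\bar hm_1,\qquad m(+\infty)=(0,1).
\end{equation}
It is analytic in $\lambda$, and $e^{i\lambda x}m$ solves the system in Definition~\ref{D:eigenvalue}. In particular, $m_2(x_0)=0$ if and only if $\lambda$ is a soliton eigenvalue of $h1_{x\geq x_0}$.

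\begin{lemma}\label{L:jost} Write $\eta=\Im\lambda$.
\begin{itemize}
\item[(i)] The function $|m|$ is nondecreasing in $x$, and $|m|\leq1$.
\item[(ii)] If $\|h\|_{L^\infty(x_0,\infty)}<\eta$ or $\|h\|_{L^2(x_0,\infty)}^2<\eta$, then
\[
|m_2(x_0)|\geq\exp\bigl\{-\eta^{-1}\|h\|_{L^2(x_0,\infty)}^2\bigr\}.
\]
\item[(iii)] If $m_2(x_0)=0$ and $\|h\|_{L^2(x_0,x_0+L)}^2<\eta$, then $|m(x_0)|\leq e^{-\eta L}$.
\item[(iv)] Let $h=u(t)$, where $u$ solves \eqref{nls}, and let $w<w_\lambda:=-4\Re\lambda$. Then, to the right of the support of $V$,
\[
(\partial_t+w\partial_x)\log|m|\leq\frac{2\eta|u|^2}{w_\lambda-w}.
\]
\end{itemize}
\end{lemma}

\begin{proof} Part (i) follows from
\begin{equation}\label{dxm}
\partial_x|m|^2=4\eta|m_1|^2.
\end{equation}

For (ii), let $h^*(x)=\int_x^\infty e^{-2\eta(x'-x)}|h(x')|\,dx'$. Either hypothesis gives $h^*<\frac12$ on $[x_0,\infty)$. The ratio $\varrho=m_1/m_2$ satisfies
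\[
\varrho(x)=-\int_x^\infty e^{2i\lambda(x'-x)}\bigl[h+\bar h\varrho^2\bigr](x')\,dx'.
\]
A continuity argument starting from $+\infty$ yields $|\varrho|\leq2h^*<1$ on $[x_0,\infty)$. As $(\log m_2)'=-\bar h\varrho$ and $\|h^*\|_{L^2}\leq\frac1{2\eta}\|h\|_{L^2}$ on this half-line, we obtain (ii).

For (iii), the ratio $\varrho=m_2/m_1$ solves $\varrho'=2i\lambda\varrho-\bar h-h\varrho^2$ with $\varrho(x_0)=0$. The same argument, run from left to right, gives $|m_2|<|m_1|$ on $[x_0,x_0+L]$. By \eqref{dxm}, we have $\partial_x|m|^2\geq2\eta|m|^2$ there, and (iii) follows from (i).

For (iv), we use that $u$ solves the cubic equation without potential in this region. The second equation of the Lax pair \cite{ZS} then reads
\[
\partial_tm=\begin{pmatrix}-4i\lambda^2+i|u|^2&2\lambda u+iu_x\\-2\lambda\bar u+i\bar u_x&-i|u|^2\end{pmatrix}m.
\]
Discarding the skew-Hermitian part of the matrix and using \eqref{dxm}, we find
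\[
\tfrac12(\partial_t+w\partial_x)|m|^2\leq-2\eta(w_\lambda-w)|m_1|^2+4\eta|u||m_1||m_2|\leq\frac{2\eta|u|^2}{w_\lambda-w}|m_2|^2.\qedhere
\]
\end{proof}

The last lemma says that a small value of $m_2$ forces a nearby zero.

\begin{lemma}\label{L:zero} Let $\mathbb D\subset\C_+$ be compact and let $\Lambda_*\in\C_+$. There exists $C\geq1$ such that every analytic function $a$ on $\C_+$ with $|a|\leq1$ and $|a(\Lambda_*)|\geq e^{-1}$ satisfies
\[
\min\bigl\{1,\operatorname{dist}(\Lambda,a^{-1}(0))\bigr\}\leq C|a(\Lambda)|^{1/C}\qtq{for}\Lambda\in\mathbb D.
\]
\end{lemma}

\begin{proof} Take a closed disc in $\C_+$ whose interior contains $\mathbb D$ and $\Lambda_*$. Write $a=a_1a_2$, where $a_1$ is the Blaschke product for $\C_+$ formed from the zeros in this disc. Then $|a_j|\leq1$ and $|a_j(\Lambda_*)|\geq e^{-1}$ for $j=1,2$. This bounds the number of factors in $a_1$. By Harnack's inequality for $-\log|a_2|$, it also bounds $|a_2|$ from below on $\mathbb D$. The result follows.
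\end{proof}

\section{The Radiation Problem}\label{S:radiation}

This section contains the proof of Theorem~\ref{T1}. We fix $\sigma$, $f$, and $K$, write $Q=Q_\sigma$, and work on $[0,T]$, where $T=K\eps^{-2}$.

Since $d\Phi(z)w=w_0\phi_0+w_1\phi_1+\OO_V(|z|^2|w|)$, the implicit function theorem shows that each small $u\in H^1$ has a unique decomposition
\begin{equation}\label{decomposition}
u=\Phi(z)+r,\qtq{where}(ir,d\Phi(z)w)=0\qtq{for all}w\in\C^2,
\end{equation}
with $z$ small. The map $u\mapsto z$ is smooth and commutes with phase rotations. We define $\ell$ to be the derivative of $u\mapsto z_1$ at $Q$. It is close to $\langle\cdot,\phi_1\rangle$, and hence surjective.

We apply \eqref{decomposition} to the solution and set
\[
z_0=\sqrt{I_0}\,e^{-i\theta},\qquad z_1=e^{-i\theta}\zeta,\qquad r=e^{-i\theta}v,\qquad\rho=|\zeta|^2+\|r\|_-.
\]
At time zero, we have $\theta=\OO(\eps)$ and $\eps^{-1}\zeta\to\ell(f)$, while $\eps^{-1}r$ converges in $L^2$ to some $f_*$. By \eqref{orbital},
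\begin{equation}\label{apriori}
|I_0-\sigma^2|+|\zeta|+\|r\|_{H^1}\lesssim\eps.
\end{equation}
The choice $w=iz$ in \eqref{decomposition} gives $(r,\Phi)=0$. Thus conservation of mass and \eqref{profile-mass} imply
\begin{equation}\label{mass}
M_0(I)+c_1\Re\zeta^2+\|r\|_{L^2}^2=\|u(0)\|_{L^2}^2+\OO(\eps^3).
\end{equation}
Here and below, the $c_j$ are real constants independent of $\eps$. In particular, $I(t)=I(0)+\OO(\eps^2)$.

We write $\mu(I)=\omega_1-\omega_0$, and we let $\Omega_\pm$ be the value of $\omega_0\pm2\mu$ at $I=(\sigma^2,0)$. We define $k_\sigma=\sqrt{\Omega_+}$.

\begin{lemma}[Modulation equations]\label{L:modulation} We have $|\dot z-X(z)|\lesssim\eps^2$, and there exists $\tilde\zeta=\zeta+\OO(\eps^2)$ such that
\begin{align}
\dot\theta&=\omega_0(I)+c_2\Re\zeta^2+\OO(\eps\rho),\label{theta}\\
\tfrac{d}{dt}\tilde\zeta&=-i\mu(I)\tilde\zeta+P(\zeta)+\mathcal L(\zeta,v)+\OO(\eps^2\rho+\rho^2),\label{zeta}\\
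i\partial_tr&=Hr+S+N(r),\label{r-eq}
\end{align}
where
\begin{equation}\label{source}
e^{i\theta}S=\zeta^2F_++\bar\zeta^2F_--2Q^2(2v+\bar v)+\OO(\eps\rho)\qtq{in}L^2_+.
\end{equation}
The objects $P$, $\mathcal L$, and $F_\pm$ do not depend on $\eps$, and they have the following properties.
\begin{itemize}
\item $P$ is a homogeneous cubic in $(\zeta,\bar\zeta)$. Its coefficient of $|\zeta|^2\zeta$ is purely imaginary and $\OO_V(\sigma^2)$.
\item $\mathcal L$ is real-bilinear, and $\mathcal L(\zeta,v)=-2i\sigma\bar\zeta\langle v,g\rangle+\OO_V(\sigma^3|\zeta|\|v\|_-)$.
\item $F_+=\sigma P_cg+\OO_V(\sigma^3)$ and $F_-=\OO_V(\sigma^3)$ in $L^2_+$.
\end{itemize}
\end{lemma}

\begin{proof} Let $Y=\dot z-X(z)$. By \eqref{profile}, equation \eqref{r-eq} holds with
\begin{equation}\label{def:S}
S=\mathcal R-i\,d\Phi\,Y+N(\Phi+r)-N(\Phi)-N(r).
\end{equation}
We pair \eqref{r-eq} with $d\Phi\,w$. We then use the time derivative of \eqref{decomposition}, the symmetry of $H+dN(\Phi)$, and the derivative of \eqref{profile}, namely
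\[
[H+dN(\Phi)]\,d\Phi\,w=i\,d^2\Phi(X,w)+i\,d\Phi\,dX\,w+d\mathcal R\,w.
\]
The terms containing $d^2\Phi(X,w)$ cancel, and we are left with
\[
(i\,d\Phi\,Y,d\Phi\,w)-(ir,d^2\Phi(Y,w))=(\mathcal R,d\Phi\,w)+(r,d\mathcal R\,w)+\OO(\|r\|_-^2|w|).
\]
The first term equals $\Re(iY\cdot\bar w)+\OO_V(|z|^2|Y||w|)$. Consequently,
\[
Y=Y'(z)+Y''(z,r)+\OO(\rho^2),
\]
where $Y'$ and $Y''$ are defined by
\[
(i\,d\Phi\,Y',d\Phi\,w)=(\mathcal R,d\Phi\,w)\qtq{and}(i\,d\Phi\,Y'',d\Phi\,w)=(r,d\mathcal R\,w).
\]
As $\mathcal R$ vanishes to second order at $z_1=0$, we have $|Y'|\lesssim|\zeta|^2$ and $|Y''|\lesssim|\zeta|\|r\|_-$. This proves that $|Y|\lesssim\eps^2$.

The function $Y'$ is smooth and commutes with phase rotations. We need three further facts about it. First, the form of $\mathcal R$ shows that the quadratic part of $e^{i\theta}Y'$ in $\zeta$ is a combination of $\zeta^2$ and $\bar\zeta^2$. Second, the functions in Lemma~\ref{L:profile} are real, so that $Y'(\bar z)=-\overline{Y'(z)}$. Hence all Taylor coefficients of $e^{i\theta}Y'$ in $(\zeta,\bar\zeta)$ are purely imaginary. Third,
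\begin{equation}\label{Y-leading}
Y_j'=-iz_1^2\bar z_0\langle g,\phi_j\rangle+(\text{a smooth function that is }\OO_V(|z|^5)).
\end{equation}

Since $\dot\theta=\omega_0-\Im(Y_0/z_0)$, the first two facts give \eqref{theta}. We define $\zeta^2F_++\bar\zeta^2F_-$ as the quadratic part of $\mathcal R-i\,d\Phi\,Y'$ at $z=(\sigma,\zeta)$. Then \eqref{source} follows from \eqref{def:S} and \eqref{apriori}, and the bounds on $F_\pm$ follow from \eqref{Y-leading}. Similarly, we define $\mathcal L(\zeta,v)$ as the part of $Y_1''((\sigma,\zeta),v)$ that is linear in $\zeta$. Its leading term comes from the term $2z_1\bar z_0w_1g$ in $d\mathcal R\,w$.

We now insert these expansions in $\dot\zeta=i(\dot\theta-\omega_1)\zeta+e^{i\theta}Y_1$ and obtain
\[
\dot\zeta=-i\mu(I)\zeta+i(a_1\zeta^2+a_2\bar\zeta^2)+P_0(\zeta)+\mathcal L(\zeta,v)+\OO(\eps^2\rho+\rho^2).
\]
The real coefficients $a_1,a_2=\OO_V(\sigma)$ are evaluated at $I_0(0)$. The cubic $P_0$ consists of the cubic part of $Y_1'(\sigma,\zeta)$ and of $ic_2\zeta\Re\zeta^2$, and so it has the properties required of $P$. Finally, we put
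\[
\tilde\zeta=\zeta+\tfrac1{\mu(I(0))}\bigl(a_1\zeta^2-\tfrac13a_2\bar\zeta^2\bigr).
\]
This removes the quadratic terms. It creates cubic terms with imaginary coefficients of size $\OO_V(\sigma^2)$, which may be evaluated at $I=(\sigma^2,0)$, along with errors of size $\OO(\eps^2\rho+\rho^2)$. This proves \eqref{zeta}.
\end{proof}

We next show that near the well, $v$ is determined by $\zeta$ once an initial transient has passed.

\begin{lemma}[Local form of the radiation]\label{L:local} We have $\|\rho\|_{L^2(0,T)}\lesssim\eps$. Moreover, there exist $U_\pm\in L^2_-$ and $S_\pm\in L^2_+$, independent of $\eps$, with
\begin{equation}\label{US}
U_+=-\sigma R(k^2)g+\OO_V(\sigma^3),\quad S_+=\sigma P_cg+\OO_V(\sigma^3),\quad U_-,S_-=\OO_V(\sigma^3),
\end{equation}
such that
\[
e(t):=\|v-\zeta^2U_+-\bar\zeta^2U_-\|_-+\|e^{i\theta}S-\zeta^2S_+-\bar\zeta^2S_-\|_+
\]
satisfies $\|e\|_{L^2(\eps^{-1},T)}=o(\eps)$ and $\|e\|_{L^1(0,T)}=o(1)$.
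\end{lemma}

\begin{proof} The orthogonality condition in \eqref{decomposition} gives
\[
(1-P_c)v=\mathcal P_1v+\mathcal P_2\bar v+\OO(\eps\rho),
\]
where $\mathcal P_1,\mathcal P_2$ are fixed finite-rank operators of norm $\OO_V(\sigma^2)$ on $L^2_-$. By \eqref{apriori}, we have $\|N(r)\|_{L_t^1L_x^2}\lesssim T\eps^3\lesssim\eps$ and $\|\zeta^2\|_{L^2(0,T)}\lesssim\eps$. We apply \eqref{strichartz} to \eqref{r-eq}. The terms linear in $v$ carry a factor $\OO_V(\sigma^2)+\OO(\eps)$ and can be absorbed. This yields
\[
\|\rho\|_{L^2(0,T)}+\|r\|_{L^6_{t,x}}\lesssim\eps,\qtq{and hence}\|N(r)\|_{L_t^1L_x^2}\lesssim T^{\frac12}\eps^3\lesssim\eps^2.
\]

We define $U_\pm$ and $S_\pm$ by the system
\[
U_\pm=\mathcal P_1U_\pm+\mathcal P_2\bar U_\mp-R(\Omega_\pm)S_\pm,\qquad S_\pm=F_\pm-2Q^2(2U_\pm+\bar U_\mp).
\]
For small $\sigma$ it is solved by a Neumann series, which also gives \eqref{US}.

Put $\zeta_+=e^{-i\theta}\zeta^2$ and $\zeta_-=e^{-i\theta}\bar\zeta^2$. Lemma~\ref{L:modulation} shows that $\dot\zeta_\pm=-i\Omega_\pm\zeta_\pm+\OO(\eps^3)$, so that
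\[
|\zeta_\pm(t-\tau)-e^{i\Omega_\pm\tau}\zeta_\pm(t)|\lesssim\eps^2\min\{1,\eps\tau\}\qtq{for}0\leq\tau\leq t.
\]
By \eqref{decay} and \eqref{resolvent}, it follows that
\[
-i\int_0^te^{-i\tau H}P_cS_\pm\,\zeta_\pm(t-\tau)\,d\tau=-\zeta_\pm(t)R(\Omega_\pm)S_\pm+\OO\bigl(\eps^{\frac52}+\eps^2\langle t\rangle^{-\frac12}\bigr)
\]
in $L^2_-$. The error is $o(\eps)$ in $L^2(0,T)$.

Let $e_1$ denote the first term in the definition of $e$. Combining the estimates above with the Duhamel formula for $P_cr$, we find
\[
e_1(t)\leq C_V\sigma^2\Bigl[e_1(t)+\int_0^t\langle\tau\rangle^{-\frac32}e_1(t-\tau)\,d\tau\Bigr]+\eps\|e^{-itH}P_cf_*\|_-+h(t),
\]
where $\|h\|_{L^2(0,T)}=o(\eps)$. Iterating this inequality bounds $e_1$ by the convolution of the last two terms with a fixed finite measure on $[0,\infty)$. By \eqref{strichartz}, we conclude that $e_1\leq\eps h_1+h_2$, where $h_1\in L^2(0,\infty)$ is independent of $\eps$ and $\|h_2\|_{L^2(0,T)}=o(\eps)$. Since $e\lesssim e_1+\eps\rho$ by \eqref{source}, this proves the $L^2$ bound. The $L^1$ bound follows by applying Cauchy--Schwarz on $[0,\eps^{-1}]$ and on $[\eps^{-1},T]$.
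\end{proof}

We can now pass to the limit. We will repeatedly use the following observation, in which $\nu\neq0$ is a fixed real number:
\begin{equation}\label{oscillation}
\text{if }|F|\lesssim\eps^2\text{ and }\dot F=i\nu F+\OO(\eps^3),\text{ then }\sup_{t\leq T}\Bigl|\int_0^tF\,dt'\Bigr|\lesssim\eps.
\end{equation}

We begin with the amplitude of the excited state. Let $s=\eps^2t$ and
\[
Z_\eps(s)=\eps^{-1}\tilde\zeta(t)\exp\Bigl\{i\int_0^t\mu(I)\,dt'\Bigr\}.
\]
By Lemma~\ref{L:local}, we may replace $v$ by $\zeta^2U_++\bar\zeta^2U_-$ in \eqref{zeta}, and all errors are then $o(\eps)$ in $L^1(0,T)$. What remains is a cubic polynomial in $(\zeta,\bar\zeta)$. By \eqref{oscillation}, only the monomial $|\zeta|^2\zeta$ contributes in the limit. Its coefficient $\Theta$ is the sum of the coefficient in $P$ and of $2i\sigma^2\langle R(k^2)g,g\rangle+\OO_V(\sigma^4)$. Therefore
\begin{equation}\label{Theta}
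D:=-2\Re\Theta=4\gamma\sigma^2+\OO_V(\sigma^4)\qtq{and}\Im\Theta=\OO_V(\sigma^2),
\end{equation}
and
\[
Z_\eps(s)=\ell(f)+\Theta\int_0^s|Z_\eps|^2Z_\eps\,ds'+o(1).
\]
Gronwall's inequality shows that $Z_\eps$ converges uniformly on $[0,K]$ to the solution of $Z'=\Theta|Z|^2Z$ with $Z(0)=\ell(f)$. In particular,
\[
|Z(s)|^2=\frac1{D(s+s_0)},\qtq{where}s_0=\frac1{D|\ell(f)|^2}.
\]

We next determine the frequency of the emitted wave. By \eqref{r-eq}, we have $\frac d{dt}\|r\|_{L^2}^2=2\Im\langle S,r\rangle$. By \eqref{US},
\[
2\Im\bigl[\langle S_+,U_+\rangle+\langle S_-,U_-\rangle\bigr]=2\gamma\sigma^2+\OO_V(\sigma^4)=c_3D,\qquad c_3=\tfrac12+\OO_V(\sigma^2).
\]
We integrate in time, using Lemma~\ref{L:local} and applying \eqref{oscillation} to $\eps^{-2}\zeta^4$. As $(|Z|^2)'=-D|Z|^4$, this gives
\[
\|r(t)\|_{L^2}^2=\text{const}-c_3\eps^2|Z(s)|^2+o(\eps^2)\qtq{for}\eps^{-1}\leq t\leq T.
\]
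On the same interval, we have $I_1=\eps^2|Z|^2+o(\eps^2)$, and so \eqref{mass} yields
\[
I_0=\text{const}-c_4\eps^2|Z|^2+c_5\Re\zeta^2+o(\eps^2),\qquad c_4=\tfrac12+\OO_V(\sigma^2).
\]
According to \eqref{omega}, the derivative of $2\omega_1-\omega_0$ at $I=0$ in the direction $(-\frac12,1)$ is $-a_{00}+8a_{01}-4a_{11}=-b(V)$. Thus
\[
(2\omega_1-\omega_0)(I)=k_\eps^2-c_6\eps^2|Z|^2+c_7\Re\zeta^2+o(\eps^2),\qquad c_6=b(V)+\OO_V(\sigma^2),
\]
for some constant $k_\eps=k_\sigma+\OO(\eps)$. On $[0,\eps^{-1}]$, this identity holds with error $\OO(\eps^2)$. We integrate it, using \eqref{theta} and applying \eqref{oscillation} to $\zeta^2$. The outcome is that
\begin{equation}\label{W}
e^{-i\theta}\zeta^2=\eps^2e^{-ik_\eps^2t}\,[W(s)+o(1)],\qtq{where}W=Z^2\exp\Bigl\{ic_6\int_0^s|Z|^2\,ds'\Bigr\},
\end{equation}
uniformly on $[0,T]$. Since $W'=(2\Theta+ic_6)|Z|^2W$, the function $W$ is a unimodular constant times
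\begin{equation}\label{W-explicit}
D^{-1}(s+s_0)^{-1+i\beta},\qtq{with}\beta=D^{-1}(c_6+2\Im\Theta).
\end{equation}

It remains to compute the wave far from the well. Let $\psi$ be the function $\psi_+$ at wavenumber $k_\eps$. We write $\psi=\psi^{\mathrm{out}}+\psi^{\mathrm{in}}$, where $\psi^{\mathrm{out}}$ is smooth and equals $1_{x>0}\,e^{ik_\eps x}$ for $|x|\geq1$. Let $[x]\geq0$ be a smooth function that equals $|x|$ for $|x|\geq1$. Given a real $\chi\in C_c^\infty(-\infty,K)$, we define
\[
\Psi=e^{-ik_\eps^2t}\Bigl\{\psi^{\mathrm{out}}\chi\bigl(\eps^2(t-\tfrac{x}{2k_\eps})\bigr)+\psi^{\mathrm{in}}\chi\bigl(\eps^2(t+\tfrac{[x]}{2k_\eps})\bigr)\Bigr\}.
\]
Each envelope moves at the group velocity of its carrier, and $H\psi=k_\eps^2\psi$. Hence
\[
|(i\partial_t-H)\Psi|\lesssim\eps^21_{|x|\lesssim1}+\eps^41_{|x|\lesssim\eps^{-2}}.
\]
The pairing of this error with $r$ is $\OO(\eps^3)$, and so is $\langle N(r),\Psi\rangle$. Moreover, $\langle r(0),\Psi(0)\rangle\to0$, because $\eps\Psi(0)\rightharpoonup0$ in $L^2$. Thus \eqref{r-eq} gives
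\[
\langle r(T),\Psi(T)\rangle=-i\int_0^T\langle S,\Psi\rangle\,dt+o(1).
\]

On the right, we may replace $\Psi$ by $e^{-ik_\eps^2t}\chi(\eps^2t)\psi$, as the difference is $\OO(\eps^2\langle x\rangle)$. By Lemma~\ref{L:local}, we may also replace $S$ by $e^{-i\theta}(\zeta^2S_++\bar\zeta^2S_-)$. The term with $S_-$ is negligible by \eqref{oscillation}, and the term with $S_+$ is described by \eqref{W}. On the left, the incoming part of $\Psi(T)$ vanishes. The outgoing part is supported where $x\gtrsim\eps^{-2}$, so we may replace $r$ by $u$. We arrive at
\[
\int_\R q_\eps(y)\chi\bigl(-\tfrac y{2k_\eps}\bigr)\,dy=-i\langle S_+,\psi\rangle\int_0^\infty W(s)\chi(s)\,ds+o(1).
\]
By \eqref{orbital}, the functions $q_\eps$ are bounded in $L^2_{\mathrm{loc}}(-2k_\sigma K,\infty)$. They therefore converge weakly to
\[
q(y)=-\tfrac{i}{2k_\sigma}\langle S_+,\psi\rangle\,W\bigl(-\tfrac y{2k_\sigma}\bigr)1_{y<0},
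\]
where $\psi$ is now taken at wavenumber $k_\sigma$. By \eqref{W-explicit}, this has the form \eqref{def:q} with $y_0=2k_\sigma s_0$ and $|c|=D^{-1}|\langle S_+,\psi\rangle|$. The estimates \eqref{c-beta} follow from \eqref{US}, \eqref{Theta}, and \eqref{W-explicit}. This completes the proof of Theorem~\ref{T1}.

\section{The Stability Problem}\label{S:stability}

We now prove Theorem~\ref{T2}. We start by finding the soliton eigenvalues of the limiting profile.

\begin{proposition}[Eigenvalues of $q$]\label{P:eigenvalues} Let $q$ be as in \eqref{def:q} with $c\neq0$, and let $\delta$ be the positive root of $\delta^2+|\beta|\delta=|c|^2$. Suppose that
\begin{equation}\label{criterion}
|c|^2\leq\delta^2(e^{2\pi\delta}-1).
\end{equation}
Then there are infinitely many $\Lambda\in\C_+$ for which the solution to
\begin{equation}\label{n-system}
n_1'=-2i\Lambda n_1+qn_2,\qquad n_2'=-\bar qn_1
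\end{equation}
with $n(0)=(0,1)$ satisfies $|n(y)|\leq C_\Lambda e^{2y\Im\Lambda}$ for $y\leq0$.
\end{proposition}

\begin{proof} Complex conjugation maps $(q,\Lambda)$ to $(\bar q,-\bar\Lambda)$, so we may assume $\beta\geq0$. Let $\alpha=\delta+\beta$, so that $\alpha\delta=|c|^2$. For $y<0$, we write
\[
n_1=e^{-2i\Lambda y}p(w),\qquad w=-2i\Lambda(y_0-y),
\]
and note that $\Re w>0$. Eliminating $n_2=e^{-2i\Lambda y}q^{-1}\partial_yp$ from \eqref{n-system}, we obtain
\[
w^2p''+(1-i\beta-w)wp'+|c|^2p=0.
\]
This equation has the solution
\[
p(w)=w^{i\alpha}U\bigl(i\alpha,1+i(\alpha+\delta),w\bigr),
\]
where $U$ is Tricomi's confluent hypergeometric function. As $w\to\infty$ in the right half-plane, we have $p\to1$ and $p'=\OO(|w|^{-2})$; see \cite[\S13.7]{DLMF}. The corresponding solution $n$ thus has the required decay. It is a nonzero multiple of $(0,1)$ at $y=0$ precisely when $p(-2i\Lambda y_0)=0$. Hence it suffices to find infinitely many zeros of $p$ in the right half-plane.

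By the connection formula \cite[(13.2.42)]{DLMF},
\begin{equation}\label{connection}
w^{i\delta}p(w)=C_1w^{i(\alpha+\delta)}+C_2+\OO(|w|)\qtq{as}w\to0,\quad\Re w>0,
\end{equation}
where
\[
C_1=\frac{\Gamma(-i(\alpha+\delta))}{\Gamma(-i\delta)}\qtq{and}C_2=\frac{\Gamma(i(\alpha+\delta))}{\Gamma(i\alpha)}.
\]
Using $|\Gamma(ix)|^2=\pi/(x\sinh\pi x)$ and \eqref{criterion}, we find
\[
1\leq\Bigl|\frac{C_2}{C_1}\Bigr|^2=\frac{\alpha\sinh\pi\alpha}{\delta\sinh\pi\delta}<\frac{|c|^2e^{\pi(\alpha+\delta)}}{\delta^2(e^{2\pi\delta}-1)}\leq e^{\pi(\alpha+\delta)}.
\]
On the other hand, $|w^{i(\alpha+\delta)}|=e^{-(\alpha+\delta)\arg w}$. As a function of $\log w$, the main term in \eqref{connection} is therefore periodic, with a sequence of zeros on a horizontal line inside the strip $|\Im\log w|<\frac\pi2$. By Rouch\'e's theorem, $p$ has a sequence of zeros in the right half-plane that tends to the origin.
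\end{proof}

With this in hand, we can follow the solitons for all time.

\begin{proof}[Proof of Theorem~\ref{T2}] We first check \eqref{criterion} for the profile in Theorem~\ref{T1}. As $|\langle g,\psi_+\rangle|^2\geq2k\gamma$, the estimates \eqref{c-beta} give $\sigma^2|c|^2\geq\frac k{8\gamma}+\OO_V(\sigma^2)$. For $\delta_1=\frac25\log\frac1\sigma$, they combine with \eqref{condition} to give
\[
\sigma^2(\delta_1^2+|\beta|\delta_1)\leq\tfrac k{10\gamma}+\OO_V(\sigma).
\]
Thus $\delta>\delta_1$ for small $\sigma$, and so $e^{2\pi\delta}>\sigma^{-5/2}$. Since $|c|^2\lesssim_V\sigma^{-2}$, condition \eqref{criterion} holds. We may also assume that $k_\sigma>\frac78k$.

We choose $n$ of the points given by Proposition~\ref{P:eigenvalues} and surround them by disjoint closed discs in $\C_+$. It suffices to treat one such disc $\mathbb D$, with center $\Lambda_0$. Let $\kappa=\min_{\mathbb D}\Im\Lambda$. We write $m(t,x,\Lambda)$ for the solution to \eqref{jost} with
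\[
h=u(t)\qtq{and}\lambda=-\tfrac12k_\eps+\eps^2\Lambda.
\]

By \eqref{orbital}, there exists $M$, independent of $K$, such that
\begin{equation}\label{M}
\|u(t)\|_{L^2(x\geq kt)}^2+\|u(t)\|_{L^\infty(x\geq kt)}^2\leq M\eps^2\qtq{for}t\geq\eps^{-2}.
\end{equation}
For such $t$ and $x\geq kt$, Lemma~\ref{L:jost} shows that $a=m_2(t,x,\cdot)$ satisfies the hypotheses of Lemma~\ref{L:zero} with $\Lambda_*=2iM$. Let $C$ be the resulting constant. We fix an integer $J>M/\kappa$ and set
\[
\nu=\frac{\kappa k}{4J},\qquad s_j=2^jK,\qquad t_j=\eps^{-2}s_j,\qquad d_j=Ce^{-\nu s_j/(2C)}.
\]
We take $K$ so large that $\sum_jd_j$ is smaller than both $1$ and the radius of $\mathbb D$, and that
\begin{equation}\label{K-choice}
C_{\Lambda_0}e^{-\kappa kK}<e^{-\nu K}\qtq{and}\tfrac12\nu K>\tfrac M\kappa.
\end{equation}
We claim that for small $\eps$ there are points $\Lambda_j\in\mathbb D$ such that
\begin{equation}\label{induction}
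|m(t_j,kt_j,\Lambda_j)|\leq e^{-\nu s_j}\qtq{and}|\Lambda_j-\Lambda_0|\leq\sum_{i<j}d_i\qtq{for all}j\geq0.
\end{equation}

We begin with $j=0$. In the variable $y$ of Theorem~\ref{T1}, the vector
\[
n^\eps=\bigl(e^{-i(k_\eps x-k_\eps^2T)}m_1,\,m_2\bigr)(T,x,\Lambda_0)
\]
solves \eqref{n-system} with $q_\eps$ in place of $q$, and $|n^\eps|\leq1$. It is therefore bounded in $H^1_{\mathrm{loc}}(-2k_\sigma K,\infty)$. By Theorem~\ref{T1}, any locally uniform limit solves \eqref{n-system} and is bounded by one. As $q=0$ for $y>0$, its first component must vanish there. So the limit is the solution from Proposition~\ref{P:eigenvalues} multiplied by a constant of modulus at most one. The point $x=kT$ corresponds to $y=(k-2k_\eps)K<-\frac12kK$. It follows that
\[
\limsup_{\eps\to0}|m(T,kT,\Lambda_0)|\leq C_{\Lambda_0}e^{-\kappa kK},
\]
and \eqref{K-choice} gives \eqref{induction} for $j=0$.

Now suppose that \eqref{induction} holds for some $j$. We apply Lemma~\ref{L:jost}(iv) along the line of speed $w=\frac32k$ that starts at $(t_j,kt_j)$. For small $\eps$, we have $w_\lambda-w\geq\frac14k$ on $\mathbb D$. By \eqref{M}, the increase of $\log|m|$ up to time $t_{j+1}$ is then $\OO(\eps^2s_j)$, uniformly in $j$. This is at most $\frac12\nu s_j$ for small $\eps$. Using Lemma~\ref{L:jost}(i), we deduce that
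\begin{equation}\label{propagated}
|m(t,x,\Lambda_j)|\leq e^{-\nu s_j/2}\qtq{for}t_j\leq t\leq t_{j+1},\quad kt\leq x\leq kt+\tfrac12k(t-t_j).
\end{equation}
By Lemma~\ref{L:zero}, at each such point $(t,x)$ the function $m_2(t,x,\cdot)$ has a zero within distance $d_j$ of $\Lambda_j$. This zero lies in $\mathbb D$.

At $t=t_{j+1}$, the interval in \eqref{propagated} has length $\frac12kt_j$. We divide it into $J$ equal parts. By \eqref{M}, one of them, say $[x_0,x_0+L]$, carries mass less than $\kappa\eps^2$. Let $\Lambda_{j+1}$ be a zero of $m_2(t_{j+1},x_0,\cdot)$ within distance $d_j$ of $\Lambda_j$. Parts (i) and (iii) of Lemma~\ref{L:jost} give
\[
|m(t_{j+1},kt_{j+1},\Lambda_{j+1})|\leq|m(t_{j+1},x_0,\Lambda_{j+1})|\leq e^{-\kappa\eps^2L}=e^{-\nu s_{j+1}}.
\]
This completes the induction.

Finally, let $t\geq K\eps^{-2}$, and choose $j$ with $t_j\leq t\leq t_{j+1}$. We have just seen that $m_2(t,kt,\cdot)$ vanishes somewhere in $\mathbb D$. Thus each disc yields a soliton eigenvalue of $u(t)1_{x\geq kt}$. If \eqref{lower} failed at time $t$, then Lemma~\ref{L:jost}(ii) and \eqref{M} would give $|m(t,kt,\Lambda_j)|\geq e^{-M/\kappa}$. This contradicts \eqref{propagated} and \eqref{K-choice}.
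\end{proof}

We conclude by constructing a potential with $b(V)=0$.

\begin{proof}[Proof of Proposition~\ref{P:example}] We first consider two point wells, $V=-h(\delta_{1}+\delta_{-1})$ with $h>1$. Zero is not a resonance, and there are exactly two eigenvalues $-\kappa_0^2<-\kappa_1^2$, determined by
\[
\kappa_0(1+\tanh\kappa_0)=h=\kappa_1(1+\coth\kappa_1).
\]
The eigenfunctions $u_0$ and $u_1$ are even and odd, respectively. They equal $e^{-\kappa_j(x-1)}$ for $x\geq1$, while
\[
u_0=\frac{\cosh\kappa_0x}{\cosh\kappa_0}\leq1\qtq{and}u_1=\frac{\sinh\kappa_1x}{\sinh\kappa_1}\leq x\qtq{on}[0,1].
\]
We use $\kappa_1\in(0,0.1]$ as the parameter. Then $0.639<\kappa_0<0.691$, and $k=(\kappa_0^2-2\kappa_1^2)^{1/2}$ lies in $(0.62,0.691)$.

Let $\psi$ be the even solution to $H\psi=k^2\psi$ that equals $\cos kx$ on $[-1,1]$. With $p=\kappa_0+2\kappa_1$, we have $p<0.891$ and $h-p>0.209$. Hence
\[
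\int_1^\infty u_0u_1^2\psi\,dx=-\frac{(h-p)\cos k+k\sin k}{p^2+k^2}<-0.4,\qtq{while}\int_0^1u_0u_1^2\psi\,dx\leq\tfrac13.
\]
Thus $\langle g,\psi\rangle\neq0$. As $\psi$ is a combination of $\psi_\pm$, we have $\gamma>0$ throughout this range.

As $\kappa_1\to0$, we have $\|\phi_1\|_{L^\infty}\to0$, and so $b$ tends to the positive limit of $\int\phi_0^4\,dx$. At $\kappa_1=0.1$, we have $\kappa_0=0.6903\ldots$, and the relevant integrals over $(0,\infty)$ are elementary. To within $10^{-3}$, they are
\[
\int u_0^2=1.479,\quad\int u_1^2=5.333,\quad\int u_0^4=0.942,\quad\int u_0^2u_1^2=0.915,\quad\int u_1^4=2.700.
\]
This gives $2b<0.44-0.92+0.39<0$. Hence $b$ changes sign on a compact interval of values of $h$, on which (i)--(iii) of Definition~\ref{D:admissible} hold.

We now replace each Dirac mass by a smooth, nonnegative, symmetric bump of unit mass. As the width of the bumps tends to zero, the Jost solutions of $H$ and their Wronskians converge, locally uniformly in $x$ and the spectral parameter, and uniformly for $h$ in this interval. For narrow bumps, the potentials are therefore admissible, and $b$ still has opposite signs at the two endpoints. By continuity, $b$ vanishes for some $h$.
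\end{proof}

\end{document}
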